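# Stable positive Einstein manifolds with generic holonomy and no continuous symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large odd $N$ we construct an Einstein metric of positive scalar curvature on a simply connected biquotient $\mathrm{Spin}(N)/\!/\mathrm{SU}(2)$. It has full holonomy, has no nonzero Killing fields even locally, and is strictly linearly stable and dynamically stable under the Ricci flow. The construction is perturbative, with small parameter $1/N$.

## 1. Introduction

We answer two questions about closed simply connected Einstein manifolds of positive scalar curvature.

1. Can such a manifold have generic holonomy and no continuous symmetry?
2. Can such a manifold be strictly stable without being homogeneous?

**Previous results.** The known constructions use special holonomy or a continuous isometry group. Kähler–Einstein Fano manifolds [Ti, CDS] often have no Killing fields, but have special holonomy. Homogeneous metrics [BWZ], bundle constructions [WZ], Sasaki–Einstein metrics [BGK] and cohomogeneity one metrics [Bö] all have Killing fields. So do the recent cohomogeneity one metrics of Cao-Labora and Rodríguez-Vázquez [CR] and the toric four-manifolds of Ozuch [Oz], Li–Sun [LS] and Chu–Stern [CS].

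An Einstein metric is *strictly linearly stable* if $L_g=\nabla^*\nabla-2\mathring R$ is positive on transverse traceless tensors. Here $(\mathring Rh)_{ij}=R_{iajb}h^{ab}$, with the sign fixed by $\mathring Rg=\mathrm{Ric}$. Many compact symmetric spaces are stable [Ko, CH]. The first non-symmetric example of positive scalar curvature was $E_7/\mathrm{PSO}(8)$, due to Schwahn, Semmelmann and Weingart [SSW]. Schwahn [Sc] found more normal homogeneous examples, and Lauret and Tolcachier [LT] studied their stability for Perelman's entropy. The survey [SS, §9] records that no others were known. To my knowledge, both questions have remained open.

**Theorem 1.** *For every sufficiently large odd $N$ there is a closed simply connected manifold $M$ of dimension $n=N(N-1)/2-3$ with a metric $g$ such that $\mathrm{Ric}_g=\lambda g$, $\lambda>0$, and:*

* *(a) $g$ has no nonzero Killing field on any open set. In particular its isometry group is finite.*
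* *(b) The holonomy group of $g$ is $\mathrm{SO}(n)$.*
* *(c) $L_g$ is positive definite on the $L^2$-orthogonal complement of $g$, and the first nonzero eigenvalue of the scalar Laplacian exceeds $2\lambda$. Thus $g$ is strictly linearly stable and dynamically stable under the Ricci flow.*

**Corollary 2.** *In every sufficiently large dimension there is a closed simply connected positive Einstein manifold with no nonzero Killing field, all of whose de Rham factors have generic holonomy.*

We do not compute the threshold for $N$.

**The idea.** Our starting point is the work of Lichtenfelz, Modin and Preston [LMP] on quantized hydrodynamics. They divide $\mathrm{SU}(N)$, with the Zeitlin metric, by the irreducibly embedded rotation group. They find that O'Neill's correction to the Ricci curvature is independent of $N$, while the natural scale of that curvature is $N^2$. They also exploit the fact that truncated spherical harmonics form a multiplicity-free representation.

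We divide $\mathrm{Spin}(N)$ by the rotation group acting irreducibly on the right and through truncated spherical harmonics on the left. The mechanism of [LMP] makes the quotient almost Einstein. Multiplicity-freeness removes all infinitesimal symmetries. We then solve the Einstein equation to every order in $1/N$ (§§3–7) and remove the remaining error by the Ricci flow (§8). The main difficulty is that the spectral gap and the initial error both have order $1/N$.

## 2. The manifolds

Let $\mathcal H_\ell$ be the real irreducible representation of $\mathrm{SO}(3)$ of dimension $2\ell+1$. Write $N=2J+1$ and put
$$q_0=1024!,\qquad \Omega=\{2^jq_0:1\le j\le 8\},\qquad b=\sum_{\ell\in\Omega}(2\ell+1).$$
Let $m$ be the largest even integer with $(m+1)^2\le N+b$. Define $a$ by $2a+1=N+b-m^2$, so that $m\le a\le 3m+3$. For large $N$, set
$$I=(\{0,\dots,m-1\}\setminus\Omega)\cup\{a\},\qquad \rho_1=\mathcal H_J,\qquad \rho_2=\bigoplus_{\ell\in I}\mathcal H_\ell .$$
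Both representations have dimension $N$. The second is multiplicity-free, and $\max I=O(\sqrt N)$.

**Lemma 3.** *If $t\ne1$, then $\rho_1(t)$ and $\rho_2(t)$ are not conjugate.*

*Proof.* Conjugacy passes to the closed subgroup generated by $t$, so we may assume $t$ has prime order $q$. If $q=2$, the traces are $\pm1$ and $-8\pm1$.

Let $q$ be odd and put $c(k)=z^k+z^{-k}$. The character $\chi_\ell$ of $\mathcal H_\ell$ satisfies $(z-2+z^{-1})\chi_\ell=c(\ell+1)-c(\ell)$. Conjugacy gives $\sum_I\chi_\ell=\chi_J$ in $\mathbb Z[z]/(z^q-1)$. After telescoping, the multisets
$$\Omega\cup\{m,a+1,J\}\qquad\text{and}\qquad(\Omega+1)\cup\{0,a,J+1\}$$
agree in $(\mathbb Z/q)/\pm$. Hence at least five ordered pairs $(i,j)$ satisfy
$$q_0(2^i-2^j)\equiv1\quad\text{or}\quad q_0(2^i+2^j)\equiv-1\pmod q .$$
If $q<1024$ there are no solutions. If $q>1024$, the first congruence has at most one solution and the second at most two. ∎

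Let $H=\mathrm{SU}(2)$ act on $G=\mathrm{Spin}(N)$ by the lift of $t\cdot x=\rho_2(t)x\rho_1(t)^{-1}$. Stabilizers lie in $\{\pm1\}$, and $-1$ acts by a central translation. So the action is free modulo its kernel, and $M=G/H$ is a closed simply connected $n$-manifold.

On $\pi_3\cong\mathbb Z$ an orbit map is multiplication by the difference of the two Dynkin indices. These have orders $N^3$ and $N^2$, so the difference is nonzero. The homotopy sequence shows that $\pi_2(M),\pi_3(M),\pi_4(M)$ are finite. Therefore
$$b_2(M)=b_4(M)=0.\tag{1}$$

## 3. Tensors on Spin(N)

Give $G$ the bi-invariant metric $g_0$ defined by $\langle y,z\rangle=-(N-2)\operatorname{tr}(yz)$ on $\mathfrak g=\mathfrak{so}(N)$. For an orthonormal basis $e_a$, write $\mathrm{ad}_a=\mathrm{ad}_{e_a}$. Repeated indices are summed, and 2-tensors are identified with endomorphisms.

**Conventions.** The norm $|T|$ is the Hilbert–Schmidt norm, and $\|T\|_k=\max_{j\le k}\sup|\nabla^jT|$. For $y\in\mathfrak g$, $|y|_{op}$ is its operator norm on $\mathbb R^N$. The product $(\cdot,\cdot)$ is the $L^2$ product for Haar probability measure. The statement $T=O(\epsilon)$ means $\|T\|_0\le C\epsilon$. **Constants never depend on $N$.**

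Contracting indices *between two different tensors* gives a tensor of norm at most the product of their norms. A trace within a single tensor may cost a factor $\sqrt{\dim G}\le N$.

We have $|\mathrm{ad}_y|=|y|$, $\mathrm{ad}_a^T\mathrm{ad}_a=1$, $\mathrm{Ric}=g_0/4$ and $\mathring Rh=\frac14\mathrm{ad}_a\,h\,\mathrm{ad}_a^T$. Hence
$$|\mathring Rh|\le\tfrac14|h|,\qquad \mathring R(y\otimes z)=\tfrac14\mathrm{ad}_y\mathrm{ad}_z^T,\qquad|\mathring R(y\otimes z)|\le\tfrac12|y|_{op}|z|.\tag{2}$$

Trivialize tensors by left translation. Then $\nabla_a=X_a+\frac12\mathrm{ad}_a$, where the left-invariant field $X_a$ acts on components. The Casimir operators of left and right translation are $\mathcal C=-X_aX_a$ and $\mathcal C'=-(X_a+\mathrm{ad}_a)(X_a+\mathrm{ad}_a)$. On all tensors put
$$L=\tfrac12(\mathcal C+\mathcal C'-1).$$
Expanding shows that $L=\nabla^*\nabla-\frac14$ on 1-forms and $L=\nabla^*\nabla-2\mathring R$ on symmetric 2-tensors (compare [Ko]). By equivariance, $L$ commutes with $\operatorname{tr}$, $d$ and $\operatorname{div}$.

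### 3.1 The low spectrum

Let $\mathcal K$ be the space of right-invariant symmetric tensors
$$s(x):y\mapsto S_xy+yS_x,\qquad S_x=x^{-1}Sx,$$
where $S$ is a traceless symmetric matrix commuting with $\rho_2$.

**Lemma 4.** *On $H$-invariant 1-forms, $L\ge\frac15$. On $H$-invariant symmetric 2-tensors, $L=-\frac12$ on $\mathbb Rg_0$, $L=\frac1{N-2}$ on $\mathcal K$, and $L\ge\frac15$ on the orthogonal complement. On $H$-invariant functions of mean zero, $L\ge\frac15$.*

*Proof.* By Peter–Weyl, the tensor fields with fibre $\mathcal W$ decompose into the spaces $\mathcal E\otimes \mathcal E'\otimes\mathrm{Hom}_G(\mathcal E\otimes \mathcal E',\mathcal W)$, with $\mathcal E,\mathcal E'$ irreducible. On such a space $L=\frac12(c_{\mathcal E}+c_{\mathcal E'}-1)$. The Casimir eigenvalue for highest weight $\mu$ is $\sum_i\mu_i(\mu_i+N-2i)/(2N-4)$. For $\mathbb R,\mathbb R^N,\Lambda^2,\mathrm{Sym}^2_0$ it equals
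$$0,\qquad\frac{N-1}{2(N-2)},\qquad1,\qquad\frac N{N-2}.$$
For all other representations it is at least $7/5$ when $N$ is large. So only the following pairs, in either order, can give $L<\frac15$.

* $(\mathbb R,\mathbb R)$ gives the constants and $\mathbb Rg_0$.
* $(\mathbb R^N,\mathbb R)$ does not occur, since $\mathbb R^N$ is not a summand of $\mathfrak g$ or $\mathrm{Sym}^2\mathfrak g$.
* $(\mathbb R^N,\mathbb R^N)$ has no $H$-invariants, since $\rho_1,\rho_2$ have no common summand.
* $(\Lambda^2,\mathbb R)$ has no $H$-invariants, since both $\rho_i$ are multiplicity-free of real type.
* $(\mathrm{Sym}_0^2,\mathbb R)$ occurs only for $\mathcal W=\mathrm{Sym}^2\mathfrak g$, with multiplicity one. As $\rho_1$ is irreducible, the invariants form $\mathcal K$. ∎

The norm of $s\in\mathcal K$ is constant, with $|s|^2=(N-2)\operatorname{tr}S^2$. For unit $s,s'\in\mathcal K$,
$$|s|_{op}\le CN^{-1/2},\qquad |s(y)|\le2|y|_{op},\qquad \mathring Rs=\kappa s\quad(|\kappa|\le\tfrac14),\tag{3}$$
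$$\operatorname{tr}s=0,\qquad\operatorname{div}s=0,\qquad\nabla_vs=-\tfrac12[\mathrm{ad}_v,s],\qquad\langle\nabla_vs,s'\rangle=0.\tag{4}$$
The statements about $\mathring R$, trace and divergence follow from Schur's lemma. The last identity holds because $S,S'$ commute, and hence $s,s'$ commute. The rest follow directly from the definition.

The formula for $\nabla s$ gives $|\nabla s|\le1$. It also shows that inserting a unit vector into any one slot of $\nabla s$ leaves a tensor of norm at most $|s|_{op}$.

**Lemma 5.** *Let $s,s'\in\mathcal K$ be unit and let $h$ be a symmetric 2-tensor. Consider $h^{ab}\langle\nabla_a\nabla_bs,s'\rangle$, or any complete contraction of*
$$\nabla h\otimes\nabla s\otimes s',\qquad h\otimes\nabla s\otimes\nabla s',\qquad\nabla^2h\otimes s\otimes s'$$
*with no trace within a single factor. Its integral is $O(N^{-1/2}\|h\|_1)$.*

*Proof.* In the first displayed type, $s'$ has one index joined to each other factor. The contraction is therefore at most $|s'|_{op}|\nabla h||\nabla s|$.

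The second type equals $\langle h,T^TT'\rangle$, where $T,T':\mathfrak g\to\mathfrak g\otimes\mathfrak g$ insert a vector into one slot of $\nabla s,\nabla s'$. Here $|T|_{op}\le|s|_{op}$ and $|T'|\le1$.

The third type reduces to the first by integration by parts and $\operatorname{div}s=\operatorname{div}s'=0$. Finally, (4) gives $\langle\nabla_a\nabla_bs,s'\rangle=-\langle\nabla_bs,\nabla_as'\rangle$. ∎

### 3.2 Tame tensors

A tensor field has *degree $\le d$* if its components are polynomials of degree $\le d$ in the entries of the image of $x$ in $\mathrm{SO}(N)$. The operators $\nabla$ and $L$ preserve this property.

**Lemma 6.** *For tensors $T$ of bounded rank and degree, $\|T\|_k\le C_k\|T\|_0$. If $T$ also lies in the sum of the eigenspaces on which $|L|\ge\frac15$, then $L^{-1}T$ has bounded degree and $\|L^{-1}T\|_0\le C\|T\|_0$.*

*Proof.* Only representations in bounded tensor powers of $\mathbb R^N$ occur. So $\mathcal C$ and $L$ have boundedly many distinct eigenvalues on these tensors, all in a bounded interval.

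The heat operator $e^{-\mathcal C}$ acts on components and contracts $\|\cdot\|_0$. For a fixed smooth function $\psi$, the operator $\psi(\mathcal C)$ is the Newton interpolation polynomial of $z\mapsto\psi(-\log z)$, evaluated at $e^{-\mathcal C}$. The divided differences are bounded by derivatives of this function. Hence $\psi(\mathcal C)$ is uniformly bounded for $\|\cdot\|_0$. This applies to $\mathcal C$ and $e^{\mathcal C}$.

Since $\mathrm{Ric}\ge0$, the reverse Poincaré inequality $2|d\,e^{-\mathcal C}f|^2\le e^{-\mathcal C}(f^2)$ holds [BGL, §4.7]. Summing it over the components of $e^{\mathcal C}T$ gives $\sum_a|X_aT|^2\le C\|T\|_0^2$. In rank $p$ we also have $\sum_a|\mathrm{ad}_aT|^2\le p^2|T|^2$. Thus $\|\nabla T\|_0\le C\|T\|_0$, and iteration proves the first claim.

Dually, $|\mathrm{ad}_aX_aT|^2\le p^2\sum_a|X_aT|^2$. So $\mathcal C'$ and $L$ are uniformly bounded too. On the relevant eigenvalues $\mu_j$, the function $1/z$ agrees with the polynomial $\big(1-\prod_j(1-z/\mu_j)\big)/z$, whose degree and coefficients are bounded. ∎

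Call a sequence $T=T_N$ of tensors of fixed rank *tame* if $\|T\|_0$ grows at most polynomially and, for all $A,k$, there is a sequence $T'$ of bounded degree with $\|T-T'\|_k=O(N^{-A})$. If $T$ is $H$-invariant, averaging makes $T'$ invariant. Lemma 6 gives
$$T\text{ tame},\quad T=O(N^{-\theta})\quad\Longrightarrow\quad\|T\|_k=O(N^{-\theta})\ \text{ for each }k.\tag{5}$$
Sums, products, contractions and covariant derivatives preserve tameness. If a tame endomorphism or $3\times3$ matrix $T$ is $O(N^{-1/2})$, the Neumann series shows that $(1+T)^{-1}$ is tame.

## 4. The quotient metric

Choose a basis of $\mathfrak{so}(3)$ whose images $\xi_1,\xi_2,\xi_3$ under $\rho_1$ are orthonormal. Let $\eta^0_\alpha$ be their counterparts under $\rho_2$, and put $\eta_\alpha(x)=x^{-1}\eta^0_\alpha x$. A standard rotation generator has squared length $(N-2)NJ(J+1)/3$ under $\rho_1$, and has operator norm $\ell$ on $\mathcal H_\ell$. Hence
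$$|\xi_\alpha|_{op}=O(N^{-1}),\qquad|\eta_\alpha|_{op}=O(N^{-3/2}),\qquad|\eta_\alpha|=O(N^{-1/2}).\tag{6}$$
Schur orthogonality gives $\|\langle\eta_\alpha,\xi_\beta\rangle\|_{L^2}=O(N^{-3/2})$.

The action is generated by the Killing fields $V_\alpha=\eta_\alpha-\xi_\alpha$. With $U_\alpha=\eta_\alpha+\xi_\alpha$,
$$\nabla_vV_\alpha=F_\alpha v,\qquad F_\alpha=\tfrac12\mathrm{ad}_{U_\alpha},\qquad|F_\alpha|\le1,\qquad|F_\alpha|_{op}=O(N^{-1}).$$
The Gram matrix $\gamma_{\alpha\beta}=\langle V_\alpha,V_\beta\rangle$ differs from the identity by $O(N^{-1/2})$ uniformly and by $O(N^{-1})$ in $L^2$. We call a function *nearly constant* if it differs from a constant by an error with these two bounds.

The vertical projection $\Pi=\gamma^{\alpha\beta}V_\alpha\otimes V_\beta$ is tame and $O(1)$. Let $P$ apply $1-\Pi$ to every slot of a tensor. Tensors on $M$ are the same as *basic* tensors on $G$, meaning $H$-invariant $T$ with $PT=T$. The quotient metric is $\check g=1-\Pi$. Its connection is $D=P\nabla$, and we write $\mathcal R$ for its operator $\mathring R$.

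For basic $T$, invariance says that $\nabla_{V_\alpha}T$ is the natural action of $F_\alpha$ on $T$. Horizontality gives $(\nabla_vT)(V_\alpha,\dots)=-T(F_\alpha v,\dots)$. Therefore
$$|\nabla T-DT|\le CN^{-1}|T|.\tag{7}$$

**Lemma 7.** *For a basic symmetric 2-tensor $h$,*
$$|D^2h-P\nabla^2h|\le CN^{-1}|h|,\qquad|\mathcal Rh-P\mathring Rh|\le CN^{-2}|h|,$$
$$D^*Dh=P\nabla^*\nabla h+O(N^{-3/2}\|h\|_1).$$

*Proof.* For horizontal $e_a,e_b$, differentiating the projections gives
$$D_aD_bh-P\nabla_a\nabla_bh=\gamma^{\alpha\beta}P\Big(-\langle F_\alpha e_a,e_b\rangle[F_\beta,h]+F_\alpha e_a\otimes hF_\beta e_b+hF_\beta e_b\otimes F_\alpha e_a\Big).$$
This proves the first bound. The horizontal trace of the right side is $O(N^{-2}|h|)$, since $F_\alpha$ is skew.

Because $\nabla_{V_\alpha}F_\beta=-\frac14\mathrm{ad}_{[V_\alpha,V_\beta]}$ is skew in $\alpha,\beta$, the vertical trace of $\nabla^2h$ is
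$$\gamma^{\alpha\beta}[F_\beta,[F_\alpha,h]]-\nabla_Yh,\qquad Y=\gamma^{\alpha\beta}F_\beta V_\alpha=\gamma^{\alpha\beta}[\xi_\alpha,\eta_\beta]=O(N^{-3/2}).$$
This proves the third bound. The second follows from O'Neill's formula [Be, Ch. 9], which here reads
$$\mathcal Rh=P\big(\mathring Rh+3\gamma^{\alpha\beta}F_\alpha hF_\beta^T\big).\tag{8}$$
∎

**Lemma 8.** *For an $H$-invariant symmetric 2-tensor $u$ and unit $s,s'\in\mathcal K$,*
$$PL(u-Pu)=O(N^{-1}\|u\|_1),\qquad\|s-Ps\|_2=O(N^{-1}),$$
$$(LPs,Ps')=\frac{(s,s')}{N-2}+O(N^{-2}).$$

*Proof.* We have
$$u-Pu=V_\alpha\otimes\omega_\alpha+\omega_\alpha\otimes V_\alpha,\qquad\omega_\alpha=\gamma^{\alpha\beta}(1-\tfrac12\Pi)uV_\beta.\tag{9}$$
Since $\nabla^*\nabla V_\alpha=V_\alpha/4$,
$$PL(V_\alpha\otimes\omega)=-2P\big(F_\alpha e_a\otimes\nabla_a\omega+\mathring R(V_\alpha\otimes\omega)\big).$$
The first claim follows from (2) and (6).

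The field $sV_\beta$ has bounded degree and is $O(N^{-1})$ by (3). So (9) and Lemma 6 give the second claim. For the third, expand $Ps=s-(s-Ps)$, do the same for $s'$, and use that $L=1/(N-2)$ on $\mathcal K$. ∎

**Lemma 9.** *The tensor $E=\mathrm{Ric}_{\check g}-\check g/4$ is tame, $E=O(N^{-1})$, and $|E|_{op}=O(N^{-2})$. Its trace is nearly constant. Its $L^2$ projection $\pi_{\mathcal K}E$ to $\mathcal K$ is $O(N^{-2})$.*

*Proof.* Put $h=1-\Pi$ in (8). By (2),
$$E=\gamma^{\alpha\beta}P\mathring R(3U_\alpha\otimes U_\beta-V_\alpha\otimes V_\beta)-3\gamma^{\alpha\beta}P(F_\alpha\Pi F_\beta^T).$$
The last term is $O(N^{-2})$ and has bounded matrix rank. Tameness and the two norm bounds follow. Also
$$\operatorname{tr}E=\tfrac32+3\gamma^{\alpha\beta}\langle\eta_\alpha,\xi_\beta\rangle+O(N^{-2}),$$
which is nearly constant.

For unit $s\in\mathcal K$, Lemma 8 and (3) give
$$\langle E,s\rangle=\kappa\gamma^{\alpha\beta}\big(3s(U_\alpha,U_\beta)-s(V_\alpha,V_\beta)\big)+O(N^{-2}).$$
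There are three kinds of terms.

* The function $s(\xi_\alpha,\xi_\beta)$ is $O(N^{-1})$ and has mean zero. Since $\|\gamma^{-1}-1\|_{L^2}=O(N^{-1})$, it contributes $O(N^{-2})$ to the integral.
* We have $s(\eta_\alpha,\xi_\beta)=\langle x^{-1}yx,\xi_\beta\rangle$ with $|y|=O(N^{-3/2})$. Its $L^2$ norm is $O(N^{-5/2})$.
* We have $s(\eta_\alpha,\eta_\beta)=O(N^{-2})$ by (3) and (6). ∎

## 5. The gauge-fixed equation to all orders

For $g=\check g+h$ on $M$, let $W$ be the DeTurck field, whose $g$-dual is $W_k=g^{ab}(D_ah_{bk}-\frac12D_kh_{ab})$. Put
$$\Phi(h)=2\mathrm{Ric}_g-\mathcal L_Wg-\tfrac12g.$$
Shi's formula [Sh, Lemma 2.1] states that
$$\Phi(h)=-g^{ab}D_aD_bh+g\,\mathcal R(g^{-1})+\mathcal R(g^{-1})\,g-\tfrac12g-Q,\tag{10}$$
where
$$\begin{aligned}Q_{ij}=g^{ab}g^{pq}\big(&\tfrac12D_ih_{pa}D_jh_{qb}+D_ah_{jp}D_qh_{ib}-D_ah_{jp}D_bh_{iq}\\&-D_jh_{pa}D_bh_{iq}-D_ih_{pa}D_bh_{jq}\big).\end{aligned}$$
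No factor $Dh$ is traced with itself, so the nonlinear terms obey dimension-free bounds. We have $\Phi(0)=2E$. If $h$ is tame and $O(N^{-1})$, then $\Phi(h)$ and $W$ are tame.

**Lemma 10.** *Let $h$ be basic with $\|h\|_2=O(N^{-1})$. For $H$-invariant symmetric $u$ and unit $s,s'\in\mathcal K$,*
$$\Phi'(h)Pu=PLu+O(N^{-1}\|u\|_2),\tag{11}$$
$$(\Phi'(h)Ps,s')=\frac{(s,s')}{N-2}+O(N^{-3/2}).\tag{12}$$

*Proof.* For basic $v$, (10) and Lemmas 7 and 9 give
$$\Phi'(0)v=D^*Dv-2\mathcal Rv+Ev+vE=PLv+O(N^{-3/2}\|v\|_1).$$
The quadratic part of $\Phi$ is
$$\Phi_2(h,h)=h^{ab}D_aD_bh-h\,\mathcal Rh-(\mathcal Rh)h+2\mathcal R(h^2)-Q_2,$$
where $Q_2$ is $Q$ with $g^{-1}$ replaced by $\check g^{-1}$. Since $\mathcal R$ is uniformly bounded,
$$\Phi'(h)v=\Phi'(0)v+2\Phi_2(h,v)+O(N^{-2}\|v\|_2),\qquad\Phi_2(h,v)=O(N^{-1}\|v\|_2).$$
Lemma 8 now gives (11). It also reduces (12) to the estimate $(\Phi_2(h,Ps),Ps')=O(N^{-3/2})$.

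Each curvature term in this expression contains $Ps$ or $Ps'$ as a factor in a matrix product. It is thus at most $C|h|(|s|_{op}+|s'|_{op})$. In the derivative terms, replace $D,Ps,Ps'$ by $\nabla,s,s'$. By (7) and Lemmas 7 and 8 this costs $O(N^{-2})$. Then apply Lemma 5. ∎

Fix an invariant symmetric $E'$ of bounded degree with $\|E-E'\|_1=O(N^{-3})$, and put $u_0=-2L^{-1}E'$. Treating $\pi_{\mathcal K}E'$ separately, Lemmas 4, 6 and 9 show that $u_0$ has bounded degree and is $O(N^{-1})$.

**Proposition 11.** *For every $A\ge2$ there is a tame basic $h$ such that*
$$\Phi(h)=O(N^{-A}),\qquad h=P(u_0+s_0)+O(N^{-2}),\tag{13}$$
*where $s_0\in\mathcal K$ and $s_0=O(N^{-1})$.*

*Proof.* For $\theta=1,\frac32,2,\dots$ put $\theta'=\max(2,\theta+\frac12)$. We construct $h$ of the stated form such that $f=\Phi(h)$ satisfies
$$f=O(N^{-\theta'}),\qquad\pi_{\mathcal K}f=O(N^{-\theta-1}).$$
For $\theta=1$, take $h=Pu_0$ and integrate (11) along the segment from $0$ to $h$.

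Given $h$ at stage $\theta$, choose an invariant symmetric $f'$ of bounded degree with $f-f'=O(N^{-\theta-2})$. Write $u=-L^{-1}f'=s+v$ with $s\in\mathcal K$ and $v\perp\mathcal K$. Both have bounded degree, and Lemmas 4 and 6 give
$$\|s\|_2=O(N^{-\theta}),\qquad\|v\|_2+\|Lv\|_0=O(N^{-\theta'}).$$
By (11),
$$\Phi(h+Pu)=f+\int_0^1\Phi'(h+tPu)Pu\,dt=O(N^{-\theta-1}).$$

Pair this identity with a unit $s'\in\mathcal K$. By (12), the contribution of $s$ cancels $(f,s')$ up to $O(N^{-\theta-3/2})$. By (11), the contribution of $v$ is
$$(PLv,s')+O(N^{-\theta'-1})=(Lv,Ps'-s')+O(N^{-\theta'-1})=O(N^{-\theta-3/2}).$$
Thus $h+Pu$ satisfies the conditions at stage $\theta+\frac12$. It has the stated form because $v=O(N^{-2})$. Finitely many steps suffice. ∎

From now on $h$ is given by Proposition 11 and $g=\check g+h$. Constants in §§5–7 may depend on $A$.

**Lemma 12.** *The function $\operatorname{tr}h$ is nearly constant, and $W=O(N^{-1})$.*

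*Proof.* By (13), $\operatorname{tr}h=-2L^{-1}\operatorname{tr}E'+O(N^{-1})$. On invariant functions of bounded degree, $L^{-1}$ is bounded both uniformly and in $L^2$. So the first claim follows from Lemma 9.

Let $\mathcal B=\operatorname{div}-\frac12d\operatorname{tr}$ on $G$, and let $\check{\mathcal B}$ be the same operator for $\check g$. For basic $T$ we have $\check{\mathcal B}T=P\mathcal BT+O(\|T\|_1)$, as the difference is a contraction with $\Pi$. By (9), $P\mathcal B(u-Pu)=O(\|u\|_1)$, because $P$ kills the term $(\operatorname{div}\omega_\alpha)V_\alpha$. Using $\mathcal Bs_0=0$, (5) and (13), we get
$$W=\check{\mathcal B}h+O(N^{-2})=-2PL^{-1}\mathcal BE'+O(N^{-1}).$$
The Bianchi identity $\check{\mathcal B}E=0$ gives $P\mathcal BE=O(N^{-1})$. Also
$$(\mathcal BE)(V_\alpha)=-\langle E,F_\alpha\rangle-\tfrac12V_\alpha(\operatorname{tr}E)=0.$$
So $\mathcal BE'=O(N^{-1})$, and Lemmas 4 and 6 finish the proof. ∎

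## 6. Spectral gaps

Let $\mu_2(g)$ be the second eigenvalue of $L_g$ on all symmetric 2-tensors, counted with multiplicity.

**Proposition 13.** *For large $N$, the metric $g$ satisfies:*

* *(i) $\mathrm{Ric}_g-g/4=O(N^{-1})$, $|\mathring R_g|_{op}\le\frac12$, and $|(\nabla^g)^k\mathrm{Rm}_g|\le n$ for $k\le3$;*
* *(ii) $(\nabla^g)^*\nabla^g\ge\frac25$ on 1-forms;*
* *(iii) $\mu_2(g)\ge\frac1{2N}$.*

*Proof.* (i) The Ricci bound follows from (5), (13) and Lemma 12. The connection difference $\Gamma=\nabla^g-D$ is a sum of three contractions of $g^{-1}$ with $Dh$, so it is tame and $O(N^{-1})$. The $(1,3)$ curvature tensors of $g$ and $\check g$ differ by terms $D\Gamma$ and $\Gamma*\Gamma$. Thus $|\mathring R_g|_{op}\le\frac14+O(N^{-1})$. Since $|\mathrm{Rm}_{g_0}|^2=\dim G/16$, the tame tensor $\mathrm{Rm}_g$ and its derivatives are $O(N)$. This proves (i).

(ii) Up to a constant factor, integration on $(M,g)$ is Haar integration with weight $w=(\det\gamma)^{-1/2}\det(1+h)^{1/2}$. We have $\log\det(1+h)=\operatorname{tr}h+O(N^{-2})$. By Lemma 12 we can rescale $w$ so that
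$$w-1=O(N^{-1/2}),\qquad\|w-1\|_{L^2}=O(N^{-1}).\tag{14}$$
On invariant 1-forms $\nabla^*\nabla\ge\frac9{20}$ by Lemma 4. So (ii) follows from (7), (14) and the bounds on $h$ and $\Gamma$.

(iii) Let
$$\ell(\phi,\psi)=\langle\nabla\phi,\nabla\psi\rangle-2\langle\mathring R\phi,\psi\rangle,$$
and let $\ell_{\check g},\ell_g$ be the corresponding expressions on $M$. Put $q(\phi,\psi)=\int_G\ell_g(\phi,\psi)\,w$.

For basic tensors, $\nabla\phi-D\phi$ is orthogonal to all horizontal tensors. So (7) and Lemma 7 give $|\ell_{\check g}-\ell|\le CN^{-2}|\phi||\psi|$. The expansions used in (i) then give
$$|\ell_g(\phi,\psi)-\ell(\phi,\psi)|\le CN^{-1}(|\phi|+|\nabla\phi|)(|\psi|+|\nabla\psi|).\tag{15}$$

We need more for $\sigma=Ps$, with $s\in\mathcal K$ unit. Up to $O(N^{-2})$, the difference $\ell_g(\sigma,\sigma)-\ell_{\check g}(\sigma,\sigma)$ is a universal linear combination of $\operatorname{tr}(h\,\sigma\,\mathcal R\sigma)$ and complete contractions of
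$$h\otimes D\sigma\otimes D\sigma,\qquad Dh\otimes D\sigma\otimes\sigma,\qquad D^2h\otimes\sigma\otimes\sigma,$$
with no trace within a factor. The first term is $O(N^{-3/2})$ by (3). The others have integral $O(N^{-3/2})$ by Lemma 5, after the replacements made in Lemma 10. With Lemma 8 we obtain
$$\int_G\ell_g(\sigma,\sigma)=\frac1{N-2}+O(N^{-3/2}).$$
By right-invariance, $\ell(s,s)$ is the constant $1/(N-2)$. Hence $\ell_g(\sigma,\sigma)=O(N^{-1})$ pointwise, and inserting $w$ costs only $O(N^{-3/2})$. For all $s\in\mathcal K$, therefore,
$$q(Ps,Ps)\ge(N^{-1}-CN^{-3/2})|s|^2.\tag{16}$$

Now let $\phi$ be basic with $(\phi,g_0)=0$. Write $\phi=s+u$ with $s\in\mathcal K$ and $u\perp\mathcal K\oplus\mathbb Rg_0$. Then $v=\phi-Ps$ is basic, and $\|v-u\|_1\le C|s|/N$. Lemma 4 and (2) give $(Lu,u)\ge c\|u\|_{H^1}^2$. Using (14) and (15), we get
$$q(v,v)\ge c'\|u\|_{H^1}^2-CN^{-2}|s|^2$$
with $c'>0$.

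For the cross term, Lemma 8 gives
$$\int_G\ell(Ps,v)=(Ls,v)+O(N^{-1}|s|\|v\|_{H^1})=O(N^{-1}|s|\|v\|_{H^1}).$$
The same bound holds for $q(Ps,v)$, by (15), the $L^2$ bound in (14), and $\|Ps\|_1\le C|s|$. Together with (16), these estimates give
$$q(\phi,\phi)\ge(N^{-1}-CN^{-3/2})|s|^2+\tfrac{c'}2\|u\|_{H^1}^2.$$
This holds on a subspace of codimension one. The min–max principle proves (iii). ∎

## 7. Removing the gauge field

The next lemma passes from integral to pointwise bounds with a loss polynomial in the dimension. Its proof uses Hamilton's gradient estimate [Ha2], in the spirit of Wang's dimension-free Harnack inequality [Wa]. From now on $\Delta=\operatorname{tr}\nabla^2$, a bar denotes the mean over $M$, and $L^2$ norms on $M$ use normalized volume.

**Lemma 14.** *Let $n$ be large and $T=5\log n$. Let $g(t)$, $0\le t\le T$, be metrics on a closed connected $n$-manifold with $|\mathrm{Ric}-g/4|\le\frac1{40}$ and $|\partial_tg|\le1/n$. Suppose $0\le f\le1$ and $(\partial_t-\Delta)f\le10f+\epsilon$, with $\epsilon\ge0$ constant. Then*
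$$\sup f(T)\le n^{50}\Big(2\,\overline{f(0)}^{\,1/2}+\epsilon\Big).$$

*Proof.* Let $u$ solve the heat equation with $u(0)=f(0)$. The maximum principle gives $f\le e^{10t}(u+\epsilon)$. To estimate $u$ we may assume $0<u<1$, by approximation.

Since $\mathrm{Ric}+\frac12\partial_tg\ge g/5$, Bochner's formula gives
$$(\partial_t-\Delta)\frac{|\nabla u|^2}u\le-\frac25\frac{|\nabla u|^2}u,\qquad(\partial_t-\Delta)(u\log u)=-\frac{|\nabla u|^2}u.$$
Put $\varphi(t)=\frac52(e^{2t/5}-1)$. Then $\varphi|\nabla u|^2/u+u\log u$ is a subsolution that starts nonpositive. Thus $\sqrt{-\log u}$ has Lipschitz constant at most $1/(2\sqrt\varphi)$.

We have $\varphi(T)\ge n^2$, and Myers' theorem bounds the diameter by $n$. So $\sqrt{-\log u(T)}$ oscillates by at most $\frac12$. It follows that
$$(\sup u(T))^2\le2\inf u(T)\le2\,\overline{u(T)}.$$
Finally, $\overline{u(T)}\le e^{T/\sqrt n}\,\overline{u(0)}\le2\,\overline{f(0)}$. ∎

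**Proposition 15.** $\mathrm{Ric}_g-g/4=O(N^{51-A/2})$.

*Proof.* Apply the operator $\mathcal B_g=\operatorname{div}_g-\frac12d\operatorname{tr}_g$ to the definition of $\Phi$. The Bianchi identity and (5) give
$$(\nabla^g)^*\nabla^gW-\mathrm{Ric}_g(W)=\mathcal B_g\Phi(h)=O(N^{1-A}).$$
By Proposition 13(i) and (ii), $\|W\|_{L^2}=O(N^{1-A})$. The same equation gives $-\Delta|W|^2\le|W|^2+CN^{1-A}$. Lemma 14, for the constant family $g$, yields $|W|^2=O(N^{101-A})$. Since $W$ is tame, (5) bounds $\mathcal L_Wg$ as required. ∎

## 8. From almost Einstein to Einstein

Ye [Ye] used the Ricci flow to deform stable, almost Einstein metrics to Einstein metrics. We need a version whose smallness threshold is polynomial in the dimension. Put
$$d(g',g)=\sup\big(|g'-g|+|\nabla^{g'}-\nabla^g|+|\mathrm{Rm}_{g'}-\mathrm{Rm}_g|\big),$$
with norms taken in $g$.

**Proposition 16.** *There are absolute constants $A_0,n_0$ with the following property. Suppose $(M^n,g)$ is closed and connected, $n\ge n_0$, and*
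$$|\mathrm{Ric}-g/4|\le n^{-A_0},\qquad|\mathring R|_{op}\le\tfrac12,\qquad|\nabla^k\mathrm{Rm}|\le n\ \ (k\le3),\qquad\mu_2(g)\ge2/n.$$
*Then $M$ has an Einstein metric $g_\infty$ with $d(g_\infty,g)\le n^{-10}$ and $\mu_2(g_\infty)\ge1/n$.*

*Proof.* Below, $c$ denotes absolute constants independent of $A_0$.

*Setup.* Run the volume-normalized Ricci flow
$$\partial_tg=-2Z,\qquad Z=\mathrm{Ric}-rg,\qquad r=\overline{\mathrm{scal}}/n.$$
Let $[0,t_*)$ be the maximal interval on which it exists and $d(g(t),g(0))<n^{-10}$.

On this interval, tensor norms and volume densities change by factors $1+O(n^{-9})$. The connection, $\mathrm{Ric}$ and $\mathring R$ change by $O(n^{-9})$. By min–max for the last inequality,
$$|Z|+|\mathrm{Ric}-g/4|\le n^{-7},\qquad|\mathring R|_{op}\le1,\qquad\mu_2\ge1/n.\tag{17}$$
The standard evolution equations [Ha1] give
$$\partial_tZ=-L_gZ-2Z^2-r'g,\qquad nr'=\overline{2|Z|^2-(\operatorname{tr}Z)^2}.$$
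In particular $|r'|\le\|Z\|_{L^2}^2$. Also $Z\perp g$ in $L^2$.

*Integral decay.* Let $e$ be a unit first eigentensor of $L_g$. Its eigenvalue is at least $-2$. Write $g=\alpha e+g^\perp$ with $g^\perp\perp e$. The identity $(L_g+2r)g=-2Z$ gives $\|g^\perp\|_{L^2}\le5\|Z\|_{L^2}$, and so $|\alpha|\ge1$. Since $Z\perp g$, we get $|(Z,e)|\le5\|Z\|_{L^2}^2$. Therefore
$$(L_gZ,Z)\ge n^{-1}\|Z\|_{L^2}^2-75\|Z\|_{L^2}^4,$$
and
$$\frac d{dt}\|Z\|_{L^2}^2=-2(L_gZ,Z)-\overline{|Z|^2\operatorname{tr}Z}\le-\frac1n\|Z\|_{L^2}^2.$$
As $|Z(0)|\le2n^{-A_0}$, it follows that $\|Z\|_{L^2}^2\le4n^{-2A_0}e^{-t/n}$.

*Pointwise decay.* We have $(\partial_t-\Delta)|Z|^2\le4|Z|^2+\|Z\|_{L^2}^2$. Use the maximum principle for $t\le T$, and Lemma 14 on $[t-T,t]$ otherwise. This gives
$$\sup|Z(t)|^2\le n^{c-A_0}e^{-t/(2n)}.\tag{18}$$

*Derivatives.* We follow Shi's argument [Sh], keeping track of $n$. Put $f_k=|\nabla^k\mathrm{Rm}|^2$. The evolution equation for $\nabla^k\mathrm{Rm}$ contains a number of contractions depending only on $k$. So, for $k\le3$,
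$$(\partial_t-\Delta)f_k\le-2f_{k+1}+n^cf_k+n^c\sum_{i+j=k}(f_if_jf_k)^{1/2}.$$
We know $f_0\le n^c$. If $f_0,\dots,f_{k-1}\le n^c$, then
$$(\partial_t-\Delta)f_k\le n^c(f_k+1),\qquad(\partial_t-\Delta)f_{k-1}\le-2f_k+n^c.$$
For a suitable absolute $c'$, the function $y=f_k+n^{c'}f_{k-1}$ therefore satisfies $(\partial_t-\Delta)y\le-y+n^c$. The maximum principle and induction give $f_k\le n^c$ for $k\le3$.

Landau's inequality $|f'|^2\le2\sup|f|\sup|f''|$ on $\mathbb R$, applied along geodesics, gives $|\nabla S|^2\le2n\sup|S|\sup|\nabla^2S|$ for any tensor $S$. Apply it to $Z$ and then to $\nabla Z$. With (18),
$$|Z|+|\nabla Z|+|\nabla^2Z|\le n^{c-A_0/8}e^{-t/(16n)}.$$

*Conclusion.* The time derivatives of the metric, connection and curvature are bounded by $n^c$ times the left side. Integrating gives $d(g(t),g(0))\le n^{c-A_0/8}$. Choose $A_0$ so that this is at most $n^{-11}$.

The curvature stays bounded, so Hamilton's continuation criterion gives $t_*=\infty$. The same derivative argument bounds all higher derivatives of curvature uniformly in time. Interpolation then gives exponential decay of every derivative of $Z$. So the flow converges smoothly to an Einstein metric, and (17) persists in the limit. ∎

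## 9. Proofs of the main results

*Proof of Theorem 1.* Take $A=4A_0+104$ in Proposition 11. For large $N$, Propositions 13 and 15 verify the hypotheses of Proposition 16. We obtain an Einstein metric $g_\infty$ with constant $\lambda=\frac14+o(1)$ and $\mu_2>0$. Proposition 13(ii) and $d(g_\infty,g)\le n^{-10}$ give
$$\nabla^*\nabla\ge\tfrac13>\lambda\quad\text{on 1-forms of }(M,g_\infty).\tag{19}$$

(a) A Killing field satisfies $\nabla^*\nabla X=\lambda X$, so it vanishes by (19). Einstein metrics are real analytic [Be, Ch. 5]. On a simply connected analytic Riemannian manifold, local Killing fields extend globally [No]. This proves (a).

(c) We have $L_{g_\infty}g_\infty=-2\lambda g_\infty$ and $\mu_2>0$. So $L_{g_\infty}$ is positive on $g_\infty^\perp$, which contains all transverse traceless tensors.

If $-\Delta f=\nu f$ with $f$ nonconstant, then $\nabla^*\nabla df=(\nu-\lambda)df$. Hence $\nu>2\lambda$ by (19).

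A strictly linearly stable Einstein metric locally maximizes the Yamabe functional ([BWZ, Theorem C]; see [SS, §2]). Kröncke [Kr] proved that such a local maximizer is dynamically stable if its first nonzero Laplace eigenvalue exceeds $2\lambda$. This proves (c).

(b) If $M$ were a Riemannian product, the metrics of the two factors would both be eigentensors with eigenvalue $-2\lambda$. This contradicts $\mu_2>0$, so $M$ is irreducible. It is not symmetric, by (a).

Since $\lambda\ne0$, Berger's classification [Be, Ch. 10] leaves the holonomy groups $\mathrm{SO}(n)$, $\mathrm U(n/2)$ and $\mathrm{Sp}(n/4)\mathrm{Sp}(1)$. The last two give a nonzero parallel form of degree 2 or 4, contradicting (1). ∎

*Proof of Corollary 2.* The dimensions for $N,N+2,N+4$ have successive differences $2N+1$ and $2N+5$, which are coprime. So every large integer is a nonnegative integer combination of these three dimensions. Take the corresponding product, with all factors scaled to the same Einstein constant. A Killing field on a closed Riemannian product is a sum of Killing fields of the factors, so it vanishes. ∎
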